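\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Mobility of algebraic cycles and log concavity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem*{Notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\wmob}{wmob}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\wmc}{wmc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\maketitle

\begin{abstract}
We disprove Lehmann's conjecture that the mobility of cycle classes is log concave, by counterexamples on flag varieties in every codimension at least two. We also prove that the weighted mobility is log concave, for cycles of any dimension on any complex projective variety.
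\end{abstract}

\section{Introduction}

Let $X$ be an $n$-dimensional integral projective variety over $\C$, and let $N_k(X)$ be the real vector space of $k$-cycles modulo numerical equivalence. Throughout, $1\leq k\leq n-1$, and $c=n-k$ is the codimension. The \emph{mobility count} $\mc(\alpha)$ of an integral class $\alpha$ is the largest $b$ such that $b$ general points of $X$ lie on an effective cycle of class $\alpha$. Following a suggestion in \cite{DELV}, Lehmann \cite{Lehmann} defined the \emph{mobility}
\[
\mob(\alpha)=\limsup_{q\to\infty}\frac{\mc(q\alpha)}{q^{n/c}/n!}.
\]
He showed that it extends to a continuous function on $N_k(X)$, homogeneous of degree $n/c$, and positive exactly on the \emph{big} classes, namely the interior of the pseudo-effective cone. For divisors on a smooth variety the mobility is the volume, which satisfies a Brunn-Minkowski inequality. This was expected to persist for all cycles.

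\begin{conj}\label{conj:main}
(Log concavity conjecture \cite{Lehmann}) For all pseudo-effective classes $\alpha,\beta\in N_k(X)$,
\[
\mob(\alpha+\beta)^{c/n}\geq \mob(\alpha)^{c/n}+\mob(\beta)^{c/n}.
\]
\end{conj}

The conjecture is also made for a variant which gives singular points more weight (see \cite{Lehmann,LX}). Let $\wmc(\alpha)$ be the largest $b$ for which there is an integer $\mu\geq 1$, such that through any $b$ points of $X$ there passes an effective cycle of class $\mu\alpha$ with multiplicity at least $\mu$ at each of them. The \emph{weighted mobility} is
\[
\wmob(\alpha)=\limsup_{q\to\infty}\frac{\wmc(q\alpha)}{q^{n/c}}.
\]
It is likewise continuous, homogeneous, and positive exactly on big classes \cite{Lehmann}. The earlier results closest to ours are the following.

\begin{enumerate}
\item For divisors on smooth varieties both functions equal the volume \cite{Lehmann}, whose log concavity can be seen from Okounkov bodies \cite{LM}.

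\item Lehmann \cite{Lehmann} also considers $\widehat{\vol}(\alpha)$, the supremum of $(A^n)$ over all big and nef divisors $A$ on birational models $\pi:X'\to X$ such that $\alpha-\pi_*A^c$ is pseudo-effective. He proves $\widehat{\vol}\leq\mob$, and $\widehat{\vol}(A^c)=\wmob(A^c)=(A^n)$ for ample $A$.

\item For curves on smooth varieties, Lehmann-Xiao \cite{LX} prove that $\wmob=\widehat{\vol}$, and that this function is log concave. They bound $\mob$ between $\widehat{\vol}$ and $n!\,\widehat{\vol}$, and show that $\mob=\widehat{\vol}$ would follow from the conjectural formula $\mob(A^{n-1})=(A^n)$.

\item For intermediate dimensions, the mobility is the basis of the Zariski decomposition of Fulger-Lehmann \cite{FL}, but log concavity was not known for either function.
\end{enumerate}

We show that the two versions of the conjecture have opposite answers.

\begin{thm}\label{thm:main}
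Fix integers $c\geq 2$, $N\geq 2$, and a real number $\delta>0$. For every sufficiently large $n$, there is an $n$-dimensional flag variety $X=G/B$ with ample divisors $A_1,\ldots,A_N$, such that
\[
\mob(A_1^c+\cdots+A_N^c)^{c/n}\leq(1+\delta)\min_i\,(A_i^n)^{c/n}\leq (1+\delta)\min_i\,\mob(A_i^c)^{c/n}.
\]
In particular Conjecture \ref{conj:main} is false in every codimension $c\geq 2$.
\end{thm}

Here log concavity predicts a factor of at least $N$ in place of $1+\delta$. Since the mobility cannot decrease when an effective class is added, the failure is as large as possible.

\begin{thm}\label{thm:weighted}
On any integral complex projective variety $X$, and for all pseudo-effective classes $\alpha,\beta\in N_k(X)$,
\[
\wmob(\alpha+\beta)^{c/n}\geq \wmob(\alpha)^{c/n}+\wmob(\beta)^{c/n}.
\]
\end{thm}

Combining these theorems with item 2 above, we obtain

\begin{cor}
In every codimension $c\geq 2$, the function $\widehat{\vol}$ is not log concave in general, and there are big classes with
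\[
\wmob(\alpha)^{c/n}\geq \frac{N}{1+\delta}\mob(\alpha)^{c/n}\geq \frac{N}{1+\delta}\,\widehat{\vol}(\alpha)^{c/n}.
\]
Thus the identity $\wmob=\widehat{\vol}$ does not extend from divisors and curves to all cycles.
\end{cor}

The proof of Thm. \ref{thm:main} has two parts. The first is that the classes of irreducible subvarieties obey Hodge index inequalities, and so form a non-convex set. This is familiar from the work of Huh \cite{Huh} and Babaee-Huh \cite{BH}. We choose the $A_i$ so that an irreducible component of a cycle in a multiple of $\sum A_i^c$ can draw on essentially one summand. It then carries only about $1/N$ of the total degree.

The second part bounds the number of general points on a subvariety in terms of its degree. A bound with a spare factor $n!$ would be useless here, because $(n!)^{c/n}$ is much larger than $N$. We obtain the sharp constant by reduction to positive characteristic (Thm. \ref{thm:upper}).

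\begin{rmk}
Our examples need $n$ to be large in terms of $c$. We do not decide Conjecture \ref{conj:main} in low dimensions, for instance for surfaces in fourfolds.
\end{rmk}

\textbf{Organisation}. Section \ref{sec:background} collects standard facts on families of cycles, vector bundles on curves, and flag varieties. In Section \ref{sec:upper} we prove the upper bound for the mobility. The counterexamples are constructed in Section \ref{sec:flag}. Section \ref{sec:weighted} proves Thm. \ref{thm:weighted}, and can be read independently of the rest.

\section{Cycles, slopes and flag varieties}\label{sec:background}

In Sections \ref{sec:background}--\ref{sec:flag} the variety $X$ is smooth. We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudo-effective, and $a_+=\max(a,0)$.

\subsection{Families through general points}

The effective cycles of a given class are parametrised by a projective Chow variety. The $b$-tuples of points which lie on such a cycle therefore form a constructible subset of $X^b$, and $b\leq \mc(\alpha)$ means that this subset is dense.

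\begin{Def}
An \emph{irreducible family} is a closed subvariety $U\subset W\times X$, flat with geometrically integral fibres over an irreducible variety $W$. It \emph{passes through $b$ general points} if the $b$-fold fibre product $U\times_W\cdots\times_W U$ dominates $X^b$.
\end{Def}

\begin{lem}\label{lem:decomposition}
Suppose $1\leq b\leq \mc(\alpha)$. Then $\alpha=\sum a_j\alpha_j$ and $b=\sum b_j$, with integers $a_j\geq 1$ and $b_j\geq 0$, where $\alpha_j$ is the class of the members of an irreducible family passing through $b_j$ general points.
\end{lem}

\begin{proof}
The variety of tuples $(Z,x_1,\ldots,x_b)$, with $Z$ effective of class $\alpha$ and $x_i\in Z$, has an irreducible component dominating $X^b$. Over a dense open subset $W$ of a finite cover of this component, the cycle $Z$ splits as $\sum a_jU_j$ for irreducible families $U_j$. Each section $x_i$ lies in some $U_j$, to which we assign it. Let $b_j$ be the number of sections assigned to $U_j$. These give a dominant map $W\to X^{b_j}$, which factors through the fibre product of $U_j$.
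\end{proof}

\begin{lem}\label{lem:baselocus}
Let $L$ be very ample, and let $b\leq h^0(X,L)-n$. Then the divisors in $|L|$ through $b$ general points have a finite base locus.
\end{lem}

\begin{proof}
Embed $X$ by $|L|$, so that the base locus is the intersection of $X$ with the span of the points. Among linearly independent $b$-tuples, finiteness of this intersection is an open condition. It is satisfied by some tuple, because a general linear subspace of codimension $n$ meets $X$ in a finite set which spans it, by Bertini's theorem and \cite[Prop. 18.10]{Harris}.
\end{proof}

If $A$ is ample and $l\gg 1$, then $c$ general members of $|lA|$ through $h^0(lA)-n$ general points intersect properly. This recovers the known inequality
\begin{equation}\label{eqn:lower}
\mob(A^c)\geq (A^n).
\end{equation}

\subsection{Slopes on curves}

Let $E$ be a vector bundle on a smooth projective curve $C$ of genus $g$, over an algebraically closed field. Its extreme Harder-Narasimhan slopes are denoted $\mu_{\max}(E)$ and $\mu_{\min}(E)$. We have
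\begin{equation}\label{eqn:h0}
h^0(C,E)\leq \rk(E)\,(\mu_{\max}(E)+1)_+.
\end{equation}
Indeed, there are no sections if $\mu_{\max}<0$, and twisting down by a point lowers $\mu_{\max}$ by one and $h^0$ by at most the rank.

For $t\in\Q$, the twist $E\langle t\rangle$ is called ample (resp. nef) if $c_1(\mathcal{O}(1))+t\cdot(\text{fibre})$ is ample (resp. nef) on the bundle $\PP(E)$ of rank one quotients. Ampleness is open in families. Over $\C$, the twist $E\langle t\rangle$ is ample if and only if $\mu_{\min}(E)+t>0$, and $\mu_{\max}(S^jE)=j\mu_{\max}(E)$; see \cite[Section 6.4]{Laz}. In positive characteristic we use the following form of a theorem of Barton \cite{Barton}.

\begin{lem}\label{lem:tensor}
In characteristic $p>0$, suppose $E_i\langle -t_i\rangle$ is nef for $1\leq i\leq r$. Then $\mu_{\min}(E_1\otimes\cdots\otimes E_r)\geq \sum t_i$.
\end{lem}

\begin{proof}
Let $F$ be the Frobenius of $C$. Nefness passes to pullbacks and quotients, and implies that the degree is non-negative. Hence $\mu_{\min}(F^{e*}E_i)\geq p^et_i$. A bundle with $\mu_{\min}\geq 2g$ is globally generated by Serre duality, so $F^{e*}E_i$ is a quotient of a sum of line bundles of degree $\lfloor p^et_i\rfloor-2g$. Any quotient bundle of $\bigotimes E_i$ thus has slope at least $p^{-e}\sum(\lfloor p^et_i\rfloor-2g)$. Now let $e\to\infty$.
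\end{proof}

We record a Riemann sum for later use. For $n\geq 2$ and $a,\nu>0$,
\begin{equation}\label{eqn:Riemann}
\lim_{l\to\infty}l^{-n}\sum_{j\geq 0}\binom{j+n-2}{n-2}(la-j\nu+1)_+
=\int_0^{a/\nu}\frac{t^{n-2}(a-t\nu)}{(n-2)!}\,dt=\frac{a^n}{n!\,\nu^{n-1}}.
\end{equation}

\subsection{Flag varieties}\label{sec:flagbackground}

Write $n=\binom m2+s$ with $0\leq s\leq m-1$. Let $G=SL_m\times SL_2^s$, so that
\[
X=G/B=Fl(\C^m)\times(\PP^1)^s
\]
has dimension $n$. We label the simple roots of $SL_m$ by $1,\ldots,m-1$, and the other simple roots by $m,\ldots,m+s-1$. The fundamental weights give nef divisor classes $\omega_j$, and $H=\sum_j\omega_j$ is very ample.

The $n$ positive roots correspond to sets $I$ of labels, namely the intervals in $\{1,\ldots,m-1\}$ and the $s$ remaining singletons. For $D=\sum d_j\omega_j$, the Weyl dimension formula gives
\begin{equation}\label{eqn:Weyl}
(D^n)=n!\prod_I x_I(D),\qquad x_I(D):=\frac{1}{|I|}\sum_{j\in I}d_j.
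\end{equation}

The classes of codimension $c$ have a basis of Schubert classes $\sigma_w$, dual to the $c$-dimensional Schubert varieties $X_w$. By Kleiman transversality \cite{Kleiman}, a class is pseudo-effective if and only if all its Schubert coefficients are non-negative.

Let $J$ be the set of odd labels in $\{1,\ldots,m-1\}$. For $S\subset J$, the flags which differ from a fixed flag only in the dimensions $j\in S$ form a Schubert variety
\[
Y_S\simeq(\PP^1)^S.
\]
The restriction of $\omega_j$ to $Y_S$ is the point class of the $j$-th factor if $j\in S$, and is zero otherwise.

\begin{lem}\label{lem:Schubert}
For $S\subset J$, the Schubert class dual to $Y_S$ is $\omega^S:=\prod_{j\in S}\omega_j$.
\end{lem}

\begin{proof}
By \cite{BGG}, the integral of $\omega^S$ over $X_w$ is computed by applying the divided difference operators $\partial_i$ along a reduced word for $w$. The $i$-th simple reflection fixes $\omega_j$ for $j\neq i$, and $\partial_i\omega_i=1$. Hence $\partial_i\omega^S$ equals $\omega^{S\setminus\{i\}}$ if $i\in S$, and vanishes otherwise. The integral is thus one if $w$ is the product of the commuting reflections labelled by $S$, and zero for all other $w$ of length $|S|$.
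\end{proof}

\section{Normal bundles and mobility}\label{sec:upper}

In this Section $X$ is any smooth complex projective variety with $n\geq2$, and $H$ is a very ample divisor.

\subsection{The minimal slope}

Consider an irreducible family of curves of $H$-degree $d$, which passes through $b\geq 2$ general points. Let $\varphi:C\to X$ be the normalisation of a general member. Its normal bundle
\[
\cN=\big(\varphi^*T_X/d\varphi(T_C)\big)/\text{torsion}
\]
has rank $n-1$. We set $\nu=\mu_{\min}(\cN)$, and let $Q$ be the last Harder-Narasimhan quotient of $\cN$, which is semistable of slope $\nu$. We denote by $\Gamma\subset C\times X$ the graph of $\varphi$. It is smooth, with conormal bundle $\varphi^*\Omega_X$.

The next two lemmas use classical arguments; compare \cite{Perrin} for the first and \cite{Hartshorne} for the second.

\begin{lem}\label{lem:interpolation}
We have $h^0(C,Q)\geq b\rk(Q)$ and $\nu\geq b-1$.
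\end{lem}

\begin{proof}
After shrinking the base $W$, we may assume that $W$ is smooth and the normalised family is smooth over $W$. The evaluation map from its $b$-fold fibre product to $X^b$ is a submersion at a general point $(w,y_1,\ldots,y_b)$. Therefore the composite
\[
T_wW\to H^0(C,\cN)\to\bigoplus_i\cN_{y_i}
\]
is onto, and so is $H^0(C,Q)\to\bigoplus_iQ_{y_i}$. This gives the first claim. It also shows that $Q(-y_1-\cdots-y_{b-1})$ is generated at $y_b$ by global sections, so has non-negative degree.
\end{proof}

\begin{lem}\label{lem:slope}
We have $\nu^{n-1}(H^n)\leq d^n$.
\end{lem}

\begin{proof}
Pull back the sections of $lH$ to $C\times X$, and filter them by the order of vanishing along $\Gamma$. The leading term of a section of order $j$ lies in $S^j\varphi^*\Omega_X\otimes\varphi^*\mathcal{O}(lH)$. Near a general point of $\varphi(C)$, the section belongs to the $j$-th power of the ideal of $\varphi(C)$. So the leading term lies in the subbundle $S^j\cN^*\otimes\varphi^*\mathcal{O}(lH)$, whose maximal slope is $ld-j\nu$. By (\ref{eqn:h0}),
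\[
h^0(X,lH)\leq\sum_{j\geq0}\binom{j+n-2}{n-2}(ld-j\nu+1)_+.
\]
We divide by $l^n$ and apply (\ref{eqn:Riemann}).
\end{proof}

\subsection{Frobenius and the factor $n!$}

The bound $b\leq\nu+1$ is too weak by a factor $n!$. To recover this factor, we run the count in Lemma \ref{lem:slope} on $p$-th powers of sections of $Q$. The filtration below is a version of the canonical filtration associated with Frobenius \cite{Sun}. Related estimates for sections on Frobenius thickenings are used for a different problem in \cite{Degree}.

\begin{prop}\label{prop:Frobenius}
We have
\[
h^0(C,Q)\leq\rk(Q)\,\frac{(\nu+nd)^n}{n!\,\nu^{n-1}}.
\]
\end{prop}

\begin{proof}
Put $h=h^0(C,Q)$, and fix a rational number $0<\eta<\nu$.
\begin{enumerate}
\item Choose $y\in C$ with $d\varphi(y)\neq0$, and $t_0,\ldots,t_n\in H^0(X,H)$ such that the functions $z_i=t_i/t_0$ are \'etale coordinates at $\varphi(y)$. The twists $\cN\langle\eta-\nu\rangle$ and $Q^*\langle\nu+\eta\rangle$ are ample.

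We spread out these data over a finitely generated subring of $\C$. After localising this ring, the following hold on every geometric closed fibre. The varieties $X,C$ are smooth, the conditions at $y$ are satisfied, the two twists are ample, and $\cN$ is a rank $n-1$ quotient bundle of $\varphi^*T_X$ which kills $d\varphi(T_C)$. By semicontinuity, $Q$ has at least $h$ independent sections. We work on such a fibre, keeping the notation. Its characteristic $p$ can be taken arbitrarily large.

\item Let $V_0\subset H^0(C,F^*Q)$ be spanned by the Frobenius pullbacks of $h$ independent sections of $Q$. The ground field is perfect, so $\dim V_0=h$. In a local frame pulled back from $Q$, the components of any element of $V_0$ are $p$-th powers.

Put $L=\mathcal{O}_X(n(p-1)H)$. Let $V$ be the space of sections of $F^*Q\boxtimes L$ on $C\times X$ of the form
\[
u=t_0^{n(p-1)}\sum_{\gamma\in\{0,\ldots,p-1\}^n}s_\gamma z^\gamma,\qquad s_\gamma\in V_0.
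\]
We trivialise $L$ near $\varphi(y)$ by $t_0^{n(p-1)}$, and define
\[
u_\lambda=\sum_\gamma s_\gamma\,\varphi^*(\partial^\lambda z^\gamma),
\]
where $\partial^\lambda$ is the ordinary partial derivative with multi-index $\lambda$. If $\gamma$ is maximal with $s_\gamma\neq 0$, then $u_\gamma=\gamma!\,s_\gamma\neq0$. Hence $\dim V=hp^n$.

\item Let $V^j\subset V$ consist of the sections which vanish to order at least $j$ along $\Gamma$. Since $u$ has degree less than $p$ in each variable, it has the Taylor expansion
\[
u=\sum_{\lambda\in\{0,\ldots,p-1\}^n}\frac{u_\lambda}{\lambda!}(z-\varphi^*z)^\lambda.
\]
Thus $u\in V^j$ if and only if $u_\lambda=0$ for all $|\lambda|<j$.

The leading term of $u\in V^j$ is a global section of $S^j\varphi^*\Omega_X\otimes F^*Q\otimes\varphi^*L$. We apply the natural bundle map $S^j\Omega_X\to(S^jT_X)^*$, which sends a form of degree $j$ to the tensor of its $j$-th derivatives. The result is a symmetric $j$-linear form $\Theta(u)$ on $\varphi^*T_X$ with values in $F^*Q\otimes\varphi^*L$, whose components are the $u_\lambda$ with $|\lambda|=j$. In particular $\Theta$ is injective on $V^j/V^{j+1}$.

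\item Suppose $j\geq 1$ and $|\lambda|=j-1$. We differentiate the identity $u_\lambda=0$ along $C$. The components of $s_\gamma$ have zero differential, so
\[
\sum_{i=1}^n u_{\lambda+e_i}\,d(\varphi^*z_i)=0.
\]
This says that $\Theta(u)$ vanishes when one argument lies in $d\varphi(T_C)$, which generically is the kernel of $\varphi^*T_X\to\cN$. For every $j\geq 0$ we therefore get an injection
\[
V^j/V^{j+1}\hookrightarrow H^0(C,E_j),\qquad E_j=(S^j\cN)^*\otimes F^*Q\otimes\varphi^*L.
\]

\item The bundle $S^j\cN\otimes F^*Q^*$ is a quotient of $\cN^{\otimes j}\otimes F^*Q^*$, and $F^*Q^*\langle p(\nu+\eta)\rangle$ is nef. Lemma \ref{lem:tensor} then gives
\[
\mu_{\max}(E_j)\leq p(\nu+\eta+nd)-j(\nu-\eta).
\]
Summing (\ref{eqn:h0}) over $j$,
\[
hp^n\leq\rk(Q)\sum_{j\geq0}\binom{j+n-2}{n-2}\big(p(\nu+\eta+nd)-j(\nu-\eta)+1\big)_+.
\]
We let $p\to\infty$ using (\ref{eqn:Riemann}), and then let $\eta\to0$. \qedhere
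\end{enumerate}
\end{proof}

\begin{cor}\label{cor:curves}
An effective curve class $\alpha$ with $d=(\alpha\cdot H)$ satisfies
\[
\mc(\alpha)\leq\frac{(H^n)}{n!}\left(\frac{d}{(H^n)}\right)^{\frac{n}{n-1}}+2^nnd.
\]
\end{cor}

\begin{proof}
The right hand side is increasing and superadditive in $d$. By Lemma \ref{lem:decomposition} it is enough to bound $b$ for an irreducible family, and we may assume $b\geq2$. If $\nu\leq nd$, then $b\leq nd+1$ by Lemma \ref{lem:interpolation}. If $\nu>nd$, then Lemma \ref{lem:interpolation} and Prop. \ref{prop:Frobenius} give
\[
n!\,b\leq\nu(1+nd/\nu)^n\leq\nu+2^nnd,
\]
and we conclude by Lemma \ref{lem:slope}.
\end{proof}

\subsection{Cycles of higher dimension}

\begin{Notation}
The \emph{normalised degree} of $\alpha\in N_k(X)$ is $\deg\alpha=(\alpha\cdot H^k)/(H^n)$. A class is called \emph{irreducible} if it is a positive real multiple of the class of an irreducible subvariety.
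\end{Notation}

\begin{lem}\label{lem:higher}
Given $\eta>0$, there is $b_0=b_0(X,H,\eta)$ with the following property. If an irreducible family of $k$-dimensional subvarieties $Z$ passes through $b\geq b_0$ general points, then
\[
b\leq(1+\eta)\frac{(H^n)}{n!}(\deg Z)^{n/c}.
\]
\end{lem}

\begin{proof}
In this proof $o(1)$ refers to $b\to\infty$, uniformly in the family. Let $l\geq 1$ be minimal with $h^0(X,lH)\geq b+n$, so that
\[
b=(1+o(1))\,l^n(H^n)/n!.
\]
Take $b$ general points, and a member $Z$ containing them. By Lemma \ref{lem:baselocus}, $k-1$ general divisors of $|lH|$ through these points meet $Z$ properly. The intersection is an effective $1$-cycle containing the points, of $H$-degree
\[
d=l^{k-1}(H^n)\deg Z.
\]
There are finitely many effective classes of this degree, so one of them has mobility count at least $b$. By Cor. \ref{cor:curves} we have $d\to\infty$, so the linear term there is negligible, and $d\geq(1-o(1))\,l^{n-1}(H^n)$. Hence $\deg Z\geq(1-o(1))\,l^c$, as required.
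\end{proof}

\begin{thm}\label{thm:upper}
Let $\alpha\in N_k(X)$ be a rational pseudo-effective class. Suppose $\tau\geq 0$, and every irreducible class $T\preceq\alpha$ has $\deg T\leq\tau$. Then
\[
\mob(\alpha)\leq(H^n)\,\deg(\alpha)\,\tau^{k/c}.
\]
\end{thm}

\begin{proof}
By homogeneity we may assume $\alpha$ is integral. Apply Lemma \ref{lem:decomposition} to $q\alpha$, with $b=\mc(q\alpha)$. There are at most $q(\alpha\cdot H^k)$ classes $\alpha_j$, and they satisfy $\deg\alpha_j\leq q\tau$ and $\sum\deg\alpha_j\leq q\deg\alpha$. Since $n/c=1+k/c$, Lemma \ref{lem:higher} gives
\[
\mc(q\alpha)\leq b_0\,q(\alpha\cdot H^k)+(1+\eta)\frac{(H^n)}{n!}\,q\deg(\alpha)\,(q\tau)^{k/c}.
\]
The first term is $o(q^{n/c})$. We let $q\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{rmk}
One can always take $\tau=\deg\alpha$. Together with (\ref{eqn:lower}), this gives $\mob(A^c)=(A^n)$ for ample $A$, the value predicted by Perrin \cite{Perrin} for space curves and by Lehmann \cite{Lehmann} in general. By \cite[Thm. 1.3]{LX}, Conjecture \ref{conj:main} therefore does hold for curves on smooth varieties.
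\end{rmk}

\section{Failure of log concavity}\label{sec:flag}

We now fix $c,N\geq2$, and take $(X,H)$ as in Section \ref{sec:flagbackground}. We also fix a rational number $0<\epsilon\leq1$, to be chosen at the end. The notation $o(1)$ refers to $n\to\infty$ with $c,N,\epsilon$ fixed.

\subsection{The divisors}

We divide the odd labels into $N$ \emph{colours},
\[
J_i=\{j\in J:\ j\equiv 2i-1 \bmod 2N\},\qquad 1\leq i\leq N,
\]
and define
\begin{equation}
B_i=2N\sum_{j\in J_i}\omega_j,\qquad A_i=B_i+\epsilon H,\qquad\alpha=\sum_{i=1}^NA_i^c.
\end{equation}
The $A_i$ are ample $\Q$-divisors, lying close to different faces of the nef cone. Nevertheless most intervals $I$ are long, and contain each colour about equally often. So from the viewpoint of (\ref{eqn:Weyl}), every $A_i$ resembles $H$.

\begin{Notation}
Let $v_j=\frac1n\sum_Ix_I(\omega_j)$. For a polynomial $P$ in the formal variables $\omega_j$, we write $P(v)$ for its value at $\omega_j=v_j$. Thus $D(v)$ is the average of the numbers $x_I(D)$ for any divisor $D$, and $H(v)=1$.
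\end{Notation}

\begin{lem}\label{lem:averages}
\begin{enumerate}
\item We have $0\leq v_j\leq 2/m$ and $B_i(v)=1+o(1)$.
\item For large $n$, we have $(A_i^n)\geq(H^n)$.
\item If $P$ is homogeneous of degree $c$ with non-negative coefficients, then the class it defines has $\deg P\leq(1+o(1))P(v)$, uniformly in $P$.
\end{enumerate}
\end{lem}

\begin{proof}
A label lies in at most $h$ of the sets $I$ of size $h$, and $h\leq m-1$. So $v_j\leq(m-1)/n\leq2/m$. Next, $|I\cap J_i|$ differs from $|I|/(2N)$ by at most one, whence
\begin{equation}\label{eqn:average}
\frac1n\sum_I|x_I(B_i)-1|\leq\frac{2N}{n}\sum_I\frac1{|I|}\leq\frac{2Nm(1+\log m)}{n}=o(1).
\end{equation}
This proves item 1.

We have $x_I(A_i)=x_I(B_i)+\epsilon\geq\epsilon$, and the logarithm is Lipschitz on $[\epsilon,\infty)$. By (\ref{eqn:Weyl}) and (\ref{eqn:average}),
\[
\frac1n\log\frac{(A_i^n)}{(H^n)}=\frac1n\sum_I\log x_I(A_i)=\log(1+\epsilon)+o(1),
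\]
which proves item 2.

For nef divisors $D_1,\ldots,D_c$, polarising (\ref{eqn:Weyl}) gives
\[
\deg(D_1\cdots D_c)=\frac{(n-c)!}{n!}\sum_{I_1,\ldots,I_c\text{ distinct}}\ \prod_{a=1}^cx_{I_a}(D_a)\leq\frac{n^c(n-c)!}{n!}\prod_{a=1}^cD_a(v).
\]
The factor $n^c(n-c)!/n!$ tends to one. Item 3 follows by applying this to each monomial of $P$.
\end{proof}

\subsection{Irreducible classes}

For a class $T$ of codimension $c$, and $S\subset J$ with $|S|=c$, we write $T_S=(T\cdot Y_S)$. By Lemma \ref{lem:Schubert} this is the coefficient of $\omega^S$ in the Schubert expansion of $T$. We call $S$ \emph{mixed} if it is not contained in a single $J_i$.

The number $(A_i^c)_S$ is $c!$ times the product of the coefficients of $\omega_j$ in $A_i$, over $j\in S$. If $S$ is mixed, then for each $i$ one of these coefficients equals $\epsilon$. Thus
\begin{equation}\label{eqn:mixed}
\alpha_S\leq K\epsilon\quad\text{for mixed $S$},\qquad K:=c!\,N(2N+1)^{c-1}.
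\end{equation}

\begin{lem}\label{lem:restriction}
Let $T$ be an irreducible class of codimension $c$, and let $Y=Y_P\simeq(\PP^1)^{2c}$ for some $P\subset J$ with $|P|=2c$. Then $T|_Y$ is zero or irreducible.
\end{lem}

\begin{proof}
We may assume $T$ is the class of an irreducible subvariety $Z$. The map $G\times X\to X\times X$, $(g,x)\mapsto(x,gx)$ is smooth, and its fibres are cosets of Borel subgroups, hence irreducible. So the preimage
\[
\{(g,y)\in G\times Y:\ gy\in Z\}
\]
of $Y\times Z$ is irreducible. Its fibre over $g\in G$ is $Y\cap g^{-1}Z$. By \cite{Kleiman}, for general $g$ this intersection is proper and generically reduced, and represents $T|_Y$. If it is not empty, then the generic fibre is irreducible over $\C(G)$. Its geometric components are Galois conjugate, so they have the same multidegrees in $Y$. Hence $T|_Y$ is a multiple of the class of one component.
\end{proof}

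\begin{prop}\label{prop:onecolour}
Let $T\preceq\alpha$ be an irreducible class. Then there is a colour $i_0$, such that $T_S\leq cK\epsilon$ whenever $S\subset J_i$ with $i\neq i_0$.
\end{prop}

\begin{proof}
Let $S\subset J_i$ and $S'\subset J_{i'}$ have size $c$, where $i\neq i'$. On $Y=Y_{S\cup S'}$ we consider the nef divisors $D=\sum_{j\in S}\omega_j$ and $D'=\sum_{j\in S'}\omega_j$, and the numbers
\[
u_a=(T|_Y\cdot D^a\cdot D'^{\,c-a})=a!\,(c-a)!\sum_{S''}T_{S''}.
\]
Here $S''$ runs over the subsets of $S\cup S'$ of size $c$ with $|S''\cap S'|=a$. Thus
\[
u_0=c!\,T_S,\qquad u_c=c!\,T_{S'}.
\]
For $a=1$ and $a=c-1$ there are $c^2$ sets $S''$, and all of them are mixed because $c\geq2$. Since $0\leq T_{S''}\leq\alpha_{S''}$, we deduce from (\ref{eqn:mixed}) that
\[
u_1\leq c!\,cK\epsilon,\qquad u_{c-1}\leq c!\,cK\epsilon.
\]

The Khovanskii-Teissier inequality \cite[Thm. 1.6.1]{Laz} says that nef divisors on an irreducible projective variety of dimension $c$ satisfy $(D_1\cdots D_c)^c\geq\prod_a(D_a^c)$. By Lemma \ref{lem:restriction} it applies to $T|_Y$, and gives $u_1^c\geq u_0^{c-1}u_c$ and $u_{c-1}^c\geq u_0u_c^{c-1}$. Hence $u_0u_c\leq u_1u_{c-1}$, so
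\[
T_S\,T_{S'}\leq(cK\epsilon)^2.
\]
Consequently at most one of the $J_i$ contains a set $S$ with $T_S>cK\epsilon$.
\end{proof}

\begin{cor}\label{cor:degree}
Put $\kappa=cK/(c!\,(2N)^c)$, and
\[
\tau_\epsilon=1+\kappa N\epsilon+N\big((1+\epsilon)^c-1\big).
\]
Then $\deg T\leq\tau_\epsilon+o(1)$, uniformly over all irreducible classes $T\preceq\alpha$.
\end{cor}

\begin{proof}
The square-free part of the polynomial $B_i^c$ is
\[
M_i=c!\,(2N)^c\sum_{S\subset J_i,\ |S|=c}\omega^S.
\]
The remainder $R=\alpha-\sum_iM_i$ is a polynomial in the $\omega_j$ with non-negative coefficients, so it defines a pseudo-effective class. With $i_0$ as in Prop. \ref{prop:onecolour}, we claim
\begin{equation}\label{eqn:domination}
T\preceq M_{i_0}+\kappa\epsilon\sum_iM_i+R.
\end{equation}
We compare Schubert coefficients, using Lemma \ref{lem:Schubert}. At $\omega^S$ with $S\subset J_i$ and $i\neq i_0$, the coefficient of $T$ is at most $cK\epsilon$, which is the coefficient of $\kappa\epsilon M_i$. At any other Schubert class, $\alpha$ and $M_{i_0}+R$ have the same coefficient, and we use $T\preceq\alpha$. This proves (\ref{eqn:domination}).

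We now evaluate the right hand side at $v$. The monomials of $B_i^c-M_i$ have a repeated label, so item 1 of Lemma \ref{lem:averages} gives
\[
0\leq B_i(v)^c-M_i(v)\leq\binom c2\frac{4N}{m}\,B_i(v)^{c-1}=o(1).
\]
Therefore $M_i(v)=1+o(1)$, and
\[
R(v)=\sum_i\big((B_i(v)+\epsilon)^c-M_i(v)\big)=N\big((1+\epsilon)^c-1\big)+o(1).
\]
The result follows from (\ref{eqn:domination}) and item 3 of Lemma \ref{lem:averages}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Thm. \ref{thm:main}]
The constant $\kappa$ depends only on $c$ and $N$, so we can choose $\epsilon$ with $\tau_\epsilon<1+\delta$. By Lemma \ref{lem:averages},
\[
\deg\alpha\leq N(1+\epsilon)^c+o(1),
\]
so $(\deg\alpha)^{c/n}\leq 1+o(1)$. Then Thm. \ref{thm:upper} and Cor. \ref{cor:degree} imply that for large $n$,
\[
\mob(\alpha)^{c/n}\leq(H^n)^{c/n}(\deg\alpha)^{c/n}\big(\tau_\epsilon+o(1)\big)^{k/n}\leq(1+\delta)(H^n)^{c/n}.
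\]
On the other hand, item 2 of Lemma \ref{lem:averages} and (\ref{eqn:lower}) give
\[
(H^n)\leq(A_i^n)\leq\mob(A_i^c),\qquad 1\leq i\leq N.
\]
This is the desired inequality. By homogeneity it is unaffected when we multiply all the $A_i$ by a common integer, to make them integral.
\end{proof}

\section{Log concavity of weighted mobility}\label{sec:weighted}

Here $X$ is any integral complex projective variety, which we embed in a projective space. We will identify $\wmob^{c/n}$ with a limit of superadditive functions.

\begin{Notation}
Let $\alpha\in N_k(X)$ be a big integral class, and let $b\geq1$. A pair of positive integers $(q,\mu)$ is \emph{$b$-admissible} for $\alpha$, if for any $b$ distinct points of $X$ there is an effective cycle of class $q\alpha$ with multiplicity at least $\mu$ at each of them. We define
\[
s_b(\alpha)=\sup\{\mu/q:\ (q,\mu)\text{ is $b$-admissible for }\alpha\}.
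\]
\end{Notation}

The number $s_b(\alpha)$ is non-increasing in $b$. Admissible pairs exist because $\wmob(\alpha)>0$, and $s_b(\alpha)$ is finite because the multiplicity of a cycle is at most its degree.

\begin{lem}\label{lem:superadditive}
For big integral classes $\alpha,\beta$, we have $s_b(\alpha+\beta)\geq s_b(\alpha)+s_b(\beta)$.
\end{lem}

\begin{proof}
Let $(q,\mu)$ and $(q',\mu')$ be $b$-admissible for $\alpha$ and $\beta$, and let $Z,Z'$ be corresponding cycles through the same $b$ points. Then $q'Z+qZ'$ has class $qq'(\alpha+\beta)$, and multiplicity at least $q'\mu+q\mu'$ at each point.
\end{proof}

The difficulty is that the limsup defining $\wmob$ could a priori be approached along different sequences for $\alpha$ and $\beta$. We rule this out by letting points collide, as is done for multi-point Seshadri constants by Biran \cite{Biran} and Ro\'e \cite{Roe}.

\begin{lem}\label{lem:collision}
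For all integers $b,r\geq1$, we have $r^c\,s_{br^n}(\alpha)\leq s_b(\alpha)$.
\end{lem}

\begin{proof}
Suppose $(q,\mu)$ is $br^n$-admissible. We show that $(q,r^c\mu)$ is $b$-admissible. Recall that the multiplicity of a cycle is the Lelong number of its current of integration, and that Lelong numbers are upper semicontinuous jointly in the current and the point \cite[Chapter III]{Demailly}.
\begin{enumerate}
\item First take $b$ distinct smooth points of $X$, with disjoint unit coordinate polydiscs centred at them. On each polydisc $\Delta$ we have the proper map
\[
\Psi:\Delta\to\Delta,\qquad\Psi(z)=(z_1^r,\ldots,z_n^r).
\]
For small $t\neq0$, the fibre $\Psi^{-1}(t,\ldots,t)$ consists of $r^n$ points, at which $\Psi$ is a local isomorphism. Let $Z_t$ be an effective cycle of class $q\alpha$ with multiplicity at least $\mu$ at all the $br^n$ points so obtained. On each polydisc, $\Psi_*Z_t$ has multiplicity at least $r^n\mu$ at $(t,\ldots,t)$.

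\item The Chow variety is compact. So along some sequence $t\to0$, the cycles $Z_t$ converge as currents to an effective cycle $Z$ of class $q\alpha$. By semicontinuity, $\operatorname{mult}_0\Psi_*Z\geq r^n\mu$.

The number $\operatorname{mult}_0\Psi_*Z$ is the generalised Lelong number of $Z$ for the weight $\log|\Psi|=r\log|z|+O(1)$. By Demailly's comparison theorem \cite[Chapter III, Thm. 7.1]{Demailly}, it equals $r^k\operatorname{mult}_0Z$. Hence $Z$ has multiplicity at least $r^{n-k}\mu$ at each of the $b$ points.

\item An arbitrary $b$-tuple of distinct points is a limit of tuples of smooth points. It is handled by one more application of compactness and semicontinuity, in the ambient projective space. \qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{prop:limit}
For any big integral class $\alpha$,
\[
\wmob(\alpha)^{c/n}=\lim_{b\to\infty}b^{c/n}s_b(\alpha)=\inf_{b\geq1}\,b^{c/n}s_b(\alpha).
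\]
\end{prop}

\begin{proof}
Fix $b$. Given $b'\geq b$, choose $r$ with $br^n\leq b'<b(r+1)^n$. Monotonicity and Lemma \ref{lem:collision} give
\[
b'^{\,c/n}s_{b'}(\alpha)\leq(1+1/r)^c\,b^{c/n}s_b(\alpha).
\]
Letting $b'\to\infty$, we see that the limit exists and equals the infimum. We denote it by $\ell$.

If $\wmc(q\alpha)\geq b$, then $s_b(\alpha)\geq1/q$ by definition. Conversely, suppose $s_b(\alpha)>1/q$, and take a $b$-admissible pair $(q',\mu)$ with $q\mu\geq q'$. Multiplying the corresponding cycles by $q$ gives cycles of class $q'(q\alpha)$ with multiplicities at least $q'$, so $\wmc(q\alpha)\geq b$. Since $b^{c/n}s_b(\alpha)\to\ell$, these two implications show that $\wmc(q\alpha)/q^{n/c}\to\ell^{\,n/c}$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm:weighted}]
For big integral classes, we multiply the inequality of Lemma \ref{lem:superadditive} by $b^{c/n}$, and let $b\to\infty$ using Prop. \ref{prop:limit}. The general case follows from the homogeneity and continuity of $\wmob$.
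\end{proof}

\begin{rmk}
Lemma \ref{lem:superadditive} explains the contrast between the two theorems. The weighted count rewards a reducible cycle whose components all pass through the same points. The ordinary count is only additive over components, so log concavity would require components which carry a large share of the degree. Prop. \ref{prop:onecolour} shows that these need not exist.
\end{rmk}

\end{document}
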